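\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prim}{Prim}

\title[Affine actions and the Baum-Connes conjecture]{Non-proper affine actions on Hilbert spaces and the Baum-Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a relative Higson-Kasparov theorem for arbitrary affine isometric actions on Hilbert spaces. A countable group with such an action satisfies the Baum-Connes conjecture with coefficients if and only if, for each point, the elements that move it by a sufficiently small amount generate a group that does. This contains Dell'Aiera's theorem on co-Haagerup Hecke pairs. It also applies to co-amenable subgroups and to all actions on CAT(0) cube complexes. For instance, the conjecture with coefficients holds for $F/[R,R]$, where $R$ is any normal subgroup of a countable free group $F$.
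\end{abstract}

\maketitle

\tableofcontents

\section{Overview and statement of the results}

Let $\Gamma$ be a countable group acting on a $C^*$-algebra $A$. The Baum-Connes conjecture with coefficients in $A$ asserts that an assembly map identifies $K_\bullet(A\rtimes_r\Gamma)$ with a group of topological origin \cite{BCH}. It does not always hold: there are counterexamples with coefficients \cite{HLS}, and counterexamples with $A=\C$ have recently been announced \cite{OAI}. One would therefore like to know which constructions preserve it.

Higson and Kasparov \cite{HK} proved the conjecture with coefficients for a-T-menable groups, that is, groups with a metrically proper affine isometric action on a Hilbert space. The conjecture also passes from the stabilizers of an action on a tree to the acting group \cite{Pi,Otree}, and it is stable under extensions up to a condition on finite subgroups of the quotient \cite{Oext,CE}. Dell'Aiera \cite{D} obtained a relative form of the Higson-Kasparov theorem: if $\Lambda<\Gamma$ is co-Haagerup, and the subgroups commensurable with $\Lambda$ satisfy the conjecture with coefficients, then $\Gamma$ satisfies it. More recently, Nishikawa and Petrosyan \cite{NP} studied the version of the conjecture with finite wreath products, which is stable under all extensions. Other recent work on extensions can be found in \cite{Zh,WWZZ}.

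A co-Haagerup subgroup is the stabilizer of a point in a Hilbert space whose orbit meets each ball in a finite set. This hypothesis forces $(\Gamma,\Lambda)$ to be a Hecke pair, and the proof in \cite{D} applies \cite{HK} to its locally compact Schlichting completion. It already fails for the usual action associated with a tree of infinite valency. So we ask: what does an \emph{arbitrary} affine isometric action say about the conjecture?

For such an action on a real Hilbert space $H$, a point $y\in H$ and $\eps>0$, put
\[
\Gamma(y,\eps)=\big\langle\, g\in\Gamma \;:\; \|gy-y\|<\eps \,\big\rangle .
\]
We call these groups the \emph{local stabilizers} of $y$. They decrease with $\eps$.

\begin{theorem}\label{main}
Let a countable group $\Gamma$ act by affine isometries on a real Hilbert space $H$, and let $A$ be a $\Gamma$-algebra. Suppose that every $y\in H$ has a local stabilizer all of whose subgroups satisfy the Baum-Connes conjecture with coefficients in $A$. Then $\Gamma$ satisfies the conjecture with coefficients in $A$. The same holds with maximal in place of reduced crossed products.

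In particular, $\Gamma$ satisfies the Baum-Connes conjecture with coefficients if and only if every point of $H$ has a local stabilizer that does.
\end{theorem}

Nothing is assumed about the action, and $\Gamma$ need not be exact. Since $A$ is fixed, the theorem also applies to the conjecture without coefficients.

\begin{corollary}\label{cor}
A countable group $\Gamma$ satisfies the Baum-Connes conjecture with coefficients in each of the following cases.
\begin{enumerate}
\item $\Gamma$ acts by affine isometries on a Hilbert space with discrete orbits, and the point stabilizers satisfy the conjecture with coefficients.
\item $\Gamma$ acts on a CAT(0) cube complex, possibly infinite dimensional and not locally finite, and the cube stabilizers satisfy the conjecture with coefficients.
\item $\Lambda<\Gamma$ is co-Haagerup or co-amenable, and all subgroups $L<\Gamma$ with $[L:L\cap\Lambda]<\infty$ satisfy the conjecture with coefficients.
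\end{enumerate}
In (3), it is enough to assume that $\Lambda$ alone satisfies the conjecture with finite wreath products.
\end{corollary}

The co-Haagerup case of (3) is the theorem of \cite{D}, and the one-dimensional case of (2) is the theorem for trees. To our knowledge, (1), the general case of (2) and the co-amenable case of (3) are new. The cubical proof in \cite{BGHN} concerns proper actions on finite dimensional complexes. Case (1) goes beyond \cite{HK} even for free actions, as the next result shows.

\begin{corollary}\label{magnus}
For every normal subgroup $R$ of a countable free group $F$, the group $F/[R,R]$ satisfies the Baum-Connes conjecture with coefficients. If $F/R$ is infinite and has property (T), then $F/[R,R]$ is not a-T-menable.
\end{corollary}

Thus every countable group, including every counterexample, is the quotient by an abelian normal subgroup of a group that satisfies the conjecture with coefficients.

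One might hope for two further improvements.
\begin{itemize}
\item The first is to replace local stabilizers by point stabilizers in Theorem \ref{main}. We show that this is false for maximal crossed products (Proposition \ref{sharp}). For reduced crossed products we do not settle it. It would imply the conjecture with coefficients for cocompact lattices of higher rank such as the one in Section \ref{lattices}.
\item The second is to assume in Corollary \ref{cor}(3) only that $\Lambda$ satisfies the conjecture with coefficients. By that corollary, this is equivalent to the open problem of whether the conjecture with coefficients passes to overgroups of finite index. We do not solve it. For one fixed coefficient algebra the answer is negative, by an example of Meyer described in \cite[Section 1]{WWZZ}.
\end{itemize}

Section \ref{local} computes local stabilizers in the cases of Corollary \ref{cor}. Section \ref{bott} attaches to an affine action a $C^*$-algebra, which takes over the role of the Schlichting completion. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{stability}. Section \ref{novikov} gives a criterion for the Novikov conjecture and applies it to the plane Cremona group. Section \ref{examples} contains the proof of Corollary \ref{magnus} and the example on point stabilizers.

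\section{Local stabilizers of affine actions}\label{local}

We write an affine isometric action as $gy=\pi_gy+b(g)$, with $\pi$ an orthogonal representation and $b$ a cocycle. A \emph{family} is a set of subgroups of $\Gamma$ closed under conjugation and under passing to subgroups. We say that the action is \emph{locally in} the family $\F$ if every point has a local stabilizer in $\F$. Balls are open.

\begin{lemma}\label{slice}
\leavevmode
\begin{enumerate}
\item Let $L=\Gamma(y,\eps)$ and $W=L\cdot B(y,\eps/2)$. Then $gW\cap W=\emptyset$ for $g\notin L$.
\item If an action is locally in $\F$, there are countably many groups $L_n\in\F$ and an action on a separable Hilbert space which is locally in the family of subgroups of conjugates of the $L_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $gl_1y_1=l_2y_2$ with $l_j\in L$ and $y_j\in B(y,\eps/2)$, then $l_2^{-1}gl_1$ moves $y$ by less than $\eps$. Hence $g\in L$.

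(2) Restrict the action to the closed affine span of an orbit, which is separable. Cover it by countably many balls $B(y_n,\eps_n/2)$ with $L_n=\Gamma(y_n,\eps_n)\in\F$. If $y$ lies in the $n$-th ball and $\eps=\eps_n-2\|y-y_n\|$, then $\Gamma(y,\eps)\subset L_n$.
\end{proof}

If the orbit of $y$ is discrete, then $\Gamma(y,\eps)$ is the stabilizer of $y$ for small $\eps$. The other cases of Corollary \ref{cor} rely on the next two propositions.

Recall that $\Lambda<\Gamma$ is
\begin{itemize}
\item \emph{co-Haagerup} if there is an affine isometric action with a $\Lambda$-fixed point $o$ such that $g\Lambda\mapsto\|go-o\|$ is proper on $\Gamma/\Lambda$;
\item \emph{co-amenable} if $\Gamma/\Lambda$ has an invariant mean, or equivalently if $\ell^2(\Gamma/\Lambda)$ has almost invariant vectors.
\end{itemize}

\begin{proposition}\label{cosets}
If $\Lambda<\Gamma$ is co-Haagerup or co-amenable, then $\Gamma$ has an affine isometric action which is locally in the family of subgroups with a finite orbit on $\Gamma/\Lambda$.
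\end{proposition}

\begin{proof}
In the co-Haagerup case, take the action of the definition and fix $y$. The function $g\Lambda\mapsto\|go-y\|$ is proper. It attains its minimum $m$ on a finite set $Y$, and is at least $m+\eps$ elsewhere, for some $\eps>0$. An element moving $y$ by less than $\eps$ maps $Y$ into $Y$. So $\Gamma(y,\eps)$ preserves $Y$.

In the co-amenable case, choose real unit vectors $\xi_n\in\ell^2(\Gamma/\Lambda)$ such that $\sum_n\|g\xi_n-\xi_n\|^2<\infty$ for all $g$. Let $\Gamma$ act on $\bigoplus_n\ell^2(\Gamma/\Lambda)$ by $(gy)_n=g(y_n+\xi_n)-\xi_n$. Given $y$, some $\eta=y_n+\xi_n$ is nonzero, because $\|y_n\|\to0$. The function $|\eta|$ attains its maximum $m$ on a finite set $Y$, and is at most $m-\eps$ elsewhere, for some $\eps>0$. Since $\|g\eta-\eta\|\le\|gy-y\|$, the group $\Gamma(y,\eps)$ preserves $Y$.
\end{proof}

\begin{proposition}\label{integral}
Let $X$ be a $\Gamma$-set and let $b$ be a cocycle with values in the module $\Z^{(X)}$ of finitely supported integer functions. For the resulting affine action on $\ell^2(X)$, every point has a local stabilizer that fixes a point of $\Z^{(X)}$.

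In particular, a group acting on a CAT(0) cube complex has an affine isometric action which is locally in the family of subgroups that stabilize a cube.
\end{proposition}

\begin{proof}
The values of $y\in\ell^2(X)$ can accumulate only at $0$. So there are $\theta\in(0,1)$ and $\eps>0$ such that they are all at distance more than $\eps$ from $\theta+\Z$. The coordinatewise rounding $r(y')=\lceil y'-\theta\rceil$ is an equivariant map $\ell^2(X)\to\Z^{(X)}$, constant on $B(y,\eps)$. Hence $\Gamma(y,\eps)$ fixes $r(y)$.

For a cube complex, let $X$ be the set of half-spaces, and let $1_v$ be the indicator function of those that contain the vertex $v$. The cocycle $b(g)=1_{gv}-1_v$ satisfies $\|b(g)\|^2=2d(v,gv)$, where $d$ is the combinatorial distance. A subgroup fixing a point of $\ell^2(X)$ thus has $d$-bounded orbits. By a theorem of Gerasimov \cite{Ge}, valid in any dimension (see also \cite{Cocubes}), it stabilizes a cube.
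\end{proof}

\section{The Bott-Dirac operator and its symbol algebra}\label{bott}

From now on, a $\Gamma$-algebra is a separable $C^*$-algebra with an action of $\Gamma$, and $\otimes$ is the minimal tensor product. The symbol $\rtimes$ stands either for the reduced crossed product throughout, or for the maximal one throughout. This section is devoted to the following statement.

\begin{proposition}\label{algebra}
Let $\Gamma$ act by affine isometries on a separable real Hilbert space $H$. There are a $\Gamma$-algebra $D$ and an invariant ideal $J\subset D$ such that:
\begin{enumerate}
\item $K_\bullet((A\otimes J)\rtimes\Gamma)=0$ for every $\Gamma$-algebra $A$;
\item $K_{\bullet+1}(A\rtimes\Gamma)$ is a direct summand of $K_\bullet((A\otimes D)\rtimes\Gamma)$ for every $\Gamma$-algebra $A$;
\item there is an equivariant Borel map $z:\Prim(D/J)\to H$.
\end{enumerate}
\end{proposition}

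The weighted Bott-Dirac operator used below, the weights of Lemma \ref{weights} and the idea of rescaling the cocycle are due to Higson and Kasparov \cite{HK}. Their theorem is stated for proper actions, so we give all the details. We do not use their algebra of a Hilbert space or their Dirac morphism. We work instead with an algebra of paths of operators, in the spirit of localization algebras \cite{Yu,Ni}.

\begin{lemma}\label{weights}
There is an orthonormal basis $(e_i)$ of $H$, whose linear span $V$ is $\pi$-invariant and contains $b(\Gamma)$, and there is a diagonal operator $he_i=h_ie_i$ on $V$, with the following properties. The $h_i$ are nonnegative, only finitely many lie below any given bound, and $\delta_g=\pi_gh\pi_g^{-1}-h$ is bounded for every $g$.
\end{lemma}

\begin{proof}
Write $\Gamma=\{g_1,g_2,\dots\}$ and let $(y_n)$ be dense in $H$. Put $V_0=0$. Let $V_n$ be spanned by $V_{n-1}$, $y_n$, $b(g_n)$ and the spaces $\pi_{g_k}^{\pm1}V_{n-1}$ for $k\le n$. Let $P_n$ be the projection onto $V_n$, and put $V=\bigcup V_n$ and $h=\sum_{n\ge0}(1-P_n)$. Then $h=n$ on the finite dimensional space $V_n\ominus V_{n-1}$, which provides the basis. For $g=g_k$ and $n\ge k$ we have $P_{n-1}\le\pi_gP_n\pi_g^{-1}\le P_{n+1}$. Summing over $n$ gives $-(k+1)\le\delta_g\le k$ as quadratic forms on $V$.
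\end{proof}

For a finite dimensional subspace $E\subset V$, let $\cS(E)$ be the space of Schwartz functions from $E$ to the complex exterior algebra of $E$. For $E\subset E'$, embed $\cS(E)$ in $\cS(E')$ by tensoring with the Gaussian $e^{-\|u\|^2/2}$ on $E'\ominus E$, normalized in $L^2$. Let $\cS$ be the union of these spaces and $\cH$ its $L^2$-completion. Let $\kappa$ be the grading operator given by the parity of the exterior degree, and $p$ the projection onto the line $\cS(0)$.

For $v\in V$, the following operators are defined on each $\cS(E)$ with $v\in E$, and hence on $\cS$:
\begin{itemize}
\item the multiplication $q(v)$ by $\langle v,\cdot\rangle$, and the unitary $e^{iq(v)}$;
\item the unitary translation $\tau(v)\xi=\xi(\cdot-v)$;
\item $a(v)=(q(v)+\partial_v)/\sqrt2$ and $a^*(v)=(q(v)-\partial_v)/\sqrt2$;
\item the contraction $c(v)$ and the exterior multiplication $c^*(v)$.
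\end{itemize}
The representation $\pi$ induces a unitary representation $\rho$ on $\cH$, which preserves $\cS$ and fixes $\cS(0)$ pointwise. For $t\ge0$, the formula
\[
U_t(g)=\tau(tb(g))\rho(g)
\]
defines a unitary representation. It commutes with $\kappa$, preserves $\cS$, and is strongly continuous in $t$.

Let $\alpha:V\to V$ be linear and symmetric. For $\xi\in\cS(E)$ and an orthonormal basis $(f_j)$ of $E$, put
\[
B(\alpha)\xi=\sum_j\big(a^*(\alpha f_j)c(f_j)+c^*(\alpha f_j)a(f_j)\big)\xi .
\]
This depends neither on the basis nor on $E$, since $a(f)$ and $c(f)$ vanish on $\cS(E)$ when $f\perp E$. The operator $B(\alpha)$ on $\cS$ is symmetric, anticommutes with $\kappa$, and is linear in $\alpha$. If $\alpha f_j=\alpha_jf_j$ for all $j$, the canonical commutation and anticommutation relations give
\begin{equation}\label{square}
B(\alpha)^2=\sum_j\alpha_j^2\big(a^*(f_j)a(f_j)+c^*(f_j)c(f_j)\big)\quad\text{on }\cS(E).
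\end{equation}
For $s\ge1$, put $\alpha_s=1+h/s$ and $B_s=B(\alpha_s)$.

\begin{lemma}\label{estimates}
Let $\xi\in\cS$ and $v\in V$.
\begin{enumerate}
\item $B_s$ is essentially self-adjoint with compact resolvent. It vanishes on $p\cH$, and $B_s^2\ge1-p$. Moreover $\|B(1)\xi\|\le\|B_s\xi\|$ and $\|B(h)\xi\|\le s\|B_s\xi\|$.
\item If $\alpha$ is bounded, then $\|B(\alpha)\xi\|\le\|\alpha\|\,\|B(1)\xi\|$.
\item $\|q(v)\xi\|^2\le\|v\|^2\big(2\|B(1)\xi\|^2+\|\xi\|^2\big)$.
\item $\rho(g)B(\alpha)\rho(g)^*=B(\pi_g\alpha\pi_g^{-1})$. Conjugating $B(\alpha)$ by $\tau(v)$ or by $e^{iq(v)}$ changes it by a bounded operator of norm at most $\|\alpha v\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply \eqref{square} with the basis $(e_i)$. Products of Hermite functions and exterior monomials form an orthonormal basis of $\cH$, contained in $\cS$, which diagonalizes $B_s^2$. The eigenvalues are the finite sums $\sum_i(1+h_i/s)^2(m_i+n_i)$, with integers $m_i\ge0$ and $n_i\in\{0,1\}$. Only finitely many basis vectors have eigenvalue below a given bound, and the eigenvalue is at least $1$ except on $p\cH$. Since $B_s$ is symmetric and preserves the eigenspaces of $B_s^2$, the spectral assertions follow. The two inequalities follow by comparing coefficients in \eqref{square}.

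(2) If $\xi\in\cS(E)$, then $B(\alpha)\xi$ is unchanged when $\alpha$ is replaced by its compression to $E+\alpha E$. Diagonalize this compression and use \eqref{square}.

(3) For a unit vector $v$, we have $q(v)^2\le q(v)^2-\partial_v^2=2a^*(v)a(v)+1\le2B(1)^2+1$ as quadratic forms.

(4) The first formula is clear. Conjugation by $\tau(v)$ sends $q(w)$ to $q(w)-\langle v,w\rangle$ and fixes $\partial_w$. Conjugation by $e^{iq(v)}$ sends $\partial_w$ to $\partial_w-i\langle v,w\rangle$ and fixes $q(w)$. Computing on $\cS(E)$ with $v,\alpha v\in E$, we find that $B(\alpha)$ changes respectively by
\[
-\tfrac1{\sqrt2}\big(c(\alpha v)+c^*(\alpha v)\big)\qquad\text{and}\qquad\tfrac i{\sqrt2}\big(c(\alpha v)-c^*(\alpha v)\big).
\]
Both operators have norm $\|\alpha v\|/\sqrt2$.
\end{proof}

We will use the following form of the resolvent identity. If $T$ and $T'$ are essentially self-adjoint on $\cS$, then
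\begin{equation}\label{resolvent}
\|(T'-T)\xi\|\le\eta\|(T+i)\xi\|\ \text{ for all }\xi\in\cS
\quad\Longrightarrow\quad
\|(T'+i)^{-1}-(T+i)^{-1}\|\le\eta .
\end{equation}

Let $\cK$ be the algebra of compact operators on $\cH$, and set
\[
\mathcal B=C_b\big([0,\infty),C_0(\R,\cK)\big),\qquad J=C_0\big([0,\infty)\times\R,\cK\big).
\]
The group acts on both by $g(d)(t,x)=U_t(g)d(t,x)U_t(g)^*$. For $s\ge1$, $t>0$ and $x\in\R$, put
\[
T_s(t,x)=x\kappa+\frac1{st}B_s,\qquad R_s(t,x)=(T_s(t,x)+i)^{-1},\qquad R_s(0,x)=(x+i)^{-1}p .
\]
Let $w_y$, for $y\in V$, be the unitary multiplier of $\mathcal B/J$ induced by $e^{iq(y)/\max(t,1)}$. Only the values $t\ge1$ matter, so
\begin{equation}\label{weyl}
w_yw_{y'}=w_{y+y'},\qquad g(w_y)=e^{-i\langle b(g),\pi_gy\rangle}\,w_{\pi_gy}.
\end{equation}

\begin{lemma}\label{path}
The map $s\mapsto R_s$ is a norm continuous path in $\mathcal B$, and $\|g(R_s)-R_s\|\to0$ as $s\to\infty$ for every $g$. The image $\dot R_s$ of $R_s$ in $\mathcal B/J$ commutes with every $w_y$, and $\|(w_y-1)\dot R_s\|\le2s\|y\|$.
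\end{lemma}

\begin{proof}
Write $T=T_s(t,x)$. Since $T^2=x^2+(st)^{-2}B_s^2$, we have
\begin{equation}\label{graph}
\|\xi\|\le\|(T+i)\xi\|,\qquad\|B_s\xi\|\le st\,\|(T+i)\xi\| .
\end{equation}
For fixed $s$ and $t$, the function $R_s(t,\cdot)$ lies in $C_0(\R,\cK)$ and has norm at most $1$. Since $B_s=B(1)+s^{-1}B(h)$, Lemma \ref{estimates}(1) together with \eqref{resolvent} and \eqref{graph} gives
\[
\|R_{s'}(t',x)-R_s(t,x)\|\le\Big|\frac{st}{s't'}-1\Big|+\Big|\frac{s^2t}{s'^2t'}-1\Big| .
\]
Also $\|R_s(t,x)-R_s(0,x)\|\le st$, because $T=x$ on $p\cH$ and $T^2\ge(st)^{-2}$ on its orthogonal complement. Hence $R_s\in\mathcal B$, and $R_s$ is continuous in $s$.

By Lemma \ref{estimates}(4),
\[
U_t(g)B_sU_t(g)^*=B_s+s^{-1}B(\delta_g)+K,\qquad\|K\|\le t\,\|(\alpha_s+s^{-1}\delta_g)b(g)\|\le tC_g,
\]
where $C_g$ does not depend on $s$, $t$ or $x$. Lemma \ref{estimates}(1)--(2) and \eqref{graph} then give
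\[
\|(U_t(g)TU_t(g)^*-T)\xi\|\le s^{-1}(\|\delta_g\|+C_g)\,\|(T+i)\xi\| .
\]
As $R_s(0,\cdot)$ is invariant, \eqref{resolvent} yields $\|g(R_s)-R_s\|\le s^{-1}(\|\delta_g\|+C_g)$.

Now let $t\ge1$. Conjugation by $e^{iq(y)/t}$ changes $T$ by an operator of norm at most $\|\alpha_sy\|/(st^2)$. This tends to $0$ as $t\to\infty$, so $w_y$ commutes with $\dot R_s$. Finally, by Lemma \ref{estimates}(3) and \eqref{graph},
\[
\|(e^{iq(y)/t}-1)\xi\|\le t^{-1}\|q(y)\xi\|\le t^{-1}\|y\|\sqrt{2s^2t^2+1}\,\|(T+i)\xi\|\le2s\|y\|\,\|(T+i)\xi\| .
\]
Since $(T+i)\cS$ is dense in $\cH$, the last assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
Let $D\subset\mathcal B$ be the preimage of the $C^*$-subalgebra of $\mathcal B/J$ generated by the elements $w_y\,g(\dot R_s)$, for $y\in V$, $g\in\Gamma$ and $s\ge1$. By \eqref{weyl} and Lemma \ref{path}, the algebra $D$ is invariant and contains the $R_s$. Each $w_y$ is a central multiplier of $D/J$, and
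\begin{equation}\label{continuity}
\|w_yd-d\|\to0\quad\text{as }\|y\|\to0,\qquad\text{for every }d\in D/J .
\end{equation}
The generators depend continuously on $y$ and $s$, so $D$ is separable.

(1) The action on $J$ is implemented by a unitary representation in its multiplier algebra. Hence $(A\otimes J)\rtimes\Gamma\cong(A\rtimes\Gamma)\otimes J$, which is contractible.

(2) Functional calculus gives $*$-homomorphisms $\beta_s:C_0(\R)\to D$ sending $(\,\cdot+i)^{-1}$ to $R_s$. For each $f$, the path $\beta_s(f)$ is continuous, $g(\beta_s(f))-\beta_s(f)\to0$, and $\beta_s(f)(0,x)=f(x)p$.

Map $D$ and $A\rtimes\Gamma$ into $(A^+\otimes D^+)\rtimes\Gamma$, where $+$ denotes unitization. There $\beta_s(f)$ asymptotically commutes with each $au_g$, and therefore with all of $A\rtimes\Gamma$. Their products lie in the ideal $(A\otimes D)\rtimes\Gamma$. Since $C_0(\R)$ is nuclear, $f\otimes\zeta\mapsto\beta_s(f)\zeta$ defines an asymptotic morphism from $C_0(\R)\otimes(A\rtimes\Gamma)$ to $(A\otimes D)\rtimes\Gamma$. Note that this requires no exactness of $\Gamma$.

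Evaluation at $t=0$ is equivariant, and induces a $*$-homomorphism
\[
(A\otimes D)\rtimes\Gamma\to\big(A\otimes C_0(\R,\cK)\big)\rtimes\Gamma\cong C_0(\R)\otimes(A\rtimes\Gamma)\otimes\cK .
\]
The isomorphism here untwists $\rho$. Since $p\rho(g)=p$, the composite with the asymptotic morphism is $f\otimes\zeta\mapsto f\otimes\zeta\otimes p$. It induces an isomorphism in $K$-theory, which proves (2).

(3) In an irreducible representation of $D/J$ with kernel $\p$, the multiplier $w_y$ acts by a scalar $w_y(\p)$, which is a continuous function of $\p$. By \eqref{weyl} and \eqref{continuity}, $y\mapsto w_y(\p)$ is a norm continuous character of $V$. So $w_y(\p)=e^{i\langle z(\p),y\rangle}$ for a unique $z(\p)\in H$. The coordinates
\[
\langle z(\p),e_i\rangle=\lim_{n\to\infty}n\operatorname{Im}w_{e_i/n}(\p)
\]
are Borel functions of $\p$, so $z$ is Borel. Finally, the identity $g(w_y)(g\p)=w_y(\p)$ and \eqref{weyl} give $\langle z(g\p)-b(g),\pi_gy\rangle=\langle z(\p),y\rangle$ for all $y\in V$. This says that $z(g\p)=gz(\p)$.
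\end{proof}

\section{Stability of the Baum-Connes conjecture}\label{stability}

\subsection{Preliminaries}

For a subgroup $L<\Gamma$ and a $\Gamma$-algebra $A$, we write $BC(L,A)$ if the assembly map $K^{top}_\bullet(L,A)\to K_\bullet(A\rtimes L)$ is bijective. This condition is invariant under conjugation of $L$. The conjecture with coefficients passes to subgroups \cite{CE}.

We use the following results of Meyer and Nest \cite{MN}.
\begin{itemize}
\item The category $KK^\Gamma$ is triangulated and has countable direct sums. Restriction to a subgroup preserves exact triangles and direct sums. The functors $A\mapsto K_\bullet(A\rtimes L)$ are homological and commute with direct sums, hence with homotopy colimits.
\item Let $N$ be the cone of the Dirac morphism of $\Gamma$. For every $L<\Gamma$ and every $\Gamma$-algebra $A$,
\begin{equation}\label{MN}
BC(L,A)\iff K_\bullet((A\otimes N)\rtimes L)=0 .
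\end{equation}
This is their description of the assembly map, combined with the fact that a Dirac morphism restricts to a Dirac morphism. It applies to both crossed products, because these have the same $K$-theory on the localizing subcategory generated by algebras induced from finite subgroups.
\end{itemize}

We also use two standard properties of both crossed products. An invariant ideal $I\subset E$ gives an ideal $I\rtimes\Gamma\subset E\rtimes\Gamma$. For $L<\Gamma$, the algebra $E\rtimes L$ embeds in $E\rtimes\Gamma$, and deleting the coefficients outside $L$ is a conditional expectation onto it.

By \eqref{MN}, Theorem \ref{main} is a vanishing statement. We prove it in three steps.
\begin{enumerate}
\item Enlarging an invariant ideal by a piece induced from $L$ changes the $K$-theory of the crossed product only by a group computed from $L$.
\item By Baire's theorem, every nonzero equivariant quotient of $D/J$ contains a piece induced from a local stabilizer. This gives the vanishing under a strong hypothesis on the coefficients.
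\item A tower of exact triangles reduces the general case to that one.
\end{enumerate}

\subsection{Proof}

The first lemma concerns quotients of crossed products, rather than crossed products of quotients. This is why exactness of $\Gamma$ is not needed.

\begin{lemma}\label{morita}
Let $E$ be a $\Gamma$-algebra and $L<\Gamma$. Let $I\subset E_0$ be ideals of $E$, with $I$ invariant under $\Gamma$ and $E_0$ invariant under $L$. Suppose that the ideals $g(E_0)$ generate $E$, and that $E_0\,g(E_0)\subset I$ for $g\notin L$. Then
\[
K_\bullet\big((E_0\rtimes L)/(I\rtimes L)\big)\cong K_\bullet\big((E\rtimes\Gamma)/(I\rtimes\Gamma)\big).
\]
\end{lemma}

\begin{proof}
The conditional expectation onto $E\rtimes L$ maps $I\rtimes\Gamma$ into $I\rtimes L$. Hence $(E_0\rtimes L)\cap(I\rtimes\Gamma)=I\rtimes L$, and $C=(E_0\rtimes L)/(I\rtimes L)$ is a subalgebra of $Q=(E\rtimes\Gamma)/(I\rtimes\Gamma)$.

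Let $a,a'\in E_0$, $e\in E$, $l,l'\in L$ and $g\in\Gamma$. The product
\[
(au_l)(eu_g)(a'u_{l'})=a\,l(e)\,(lg)(a')\,u_{lgl'}
\]
lies in $E_0\rtimes L$ if $g\in L$, and in $I\rtimes\Gamma$ otherwise. So $CQC\subset C$, and $C$ is hereditary. The ideal generated by $C$ contains the images of all the $g(E_0)$, so $C$ is full. The inclusion of a full hereditary subalgebra is an isomorphism in $K$-theory \cite{Br}.
\end{proof}

\begin{proposition}\label{weak}
Suppose that $\Gamma$ has an affine isometric action on a separable Hilbert space $H$ which is locally in $\F$. Let $A$ be a $\Gamma$-algebra such that $K_\bullet((A\otimes C)\rtimes L)=0$ for all $L\in\F$ and all $L$-algebras $C$. Then $K_\bullet(A\rtimes\Gamma)=0$.
\end{proposition}

\begin{proof}
Take $D$, $J$ and $z$ from Proposition \ref{algebra}. Consider the invariant ideals $I$ of $D$ that contain $J$ and satisfy $K_\bullet((A\otimes I)\rtimes\Gamma)=0$. The ideal $J$ is one of them. By continuity of $K$-theory and Zorn's lemma, there is a maximal one, $I$. By Proposition \ref{algebra}(2), it suffices to show that $I=D$.

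Suppose not. Then $Z=\Prim(D/I)$ is a nonempty closed invariant subset of $\Prim(D/J)$. It is second countable, and it is a Baire space \cite[3.4.13]{Di}. Cover $H$ by countably many balls $B(y,\eps/2)$ with $\Gamma(y,\eps)\in\F$. The preimage under $z$ of one of these balls is not meagre in $Z$. For that ball, put
\[
L=\Gamma(y,\eps),\qquad M=Z\cap z^{-1}\big(L\cdot B(y,\eps/2)\big).
\]
The set $M$ is Borel, $L$-invariant and not meagre. By Lemma \ref{slice}(1), $gM\cap M=\emptyset$ for $g\notin L$.

Let $O$ be the union of all open sets $O'\subset Z$ such that $O'\setminus M$ is meagre. It is $L$-invariant. It is nonempty because $M$ has the Baire property, and $O\setminus M$ is meagre by second countability. For $g\notin L$, the open set $O\cap gO$ is contained in $(O\setminus M)\cup g(O\setminus M)$. It is therefore meagre, and hence empty.

Let $E_0\supsetneq I$ be the ideal of $D$ such that $\Prim(E_0/I)=O$. It is $L$-invariant, and $E_0\cap g(E_0)=I$ for $g\notin L$. Let $E$ be the ideal generated by the $g(E_0)$. Lemma \ref{morita} applies to $A\otimes I\subset A\otimes E_0\subset A\otimes E$. By hypothesis, both $(A\otimes I)\rtimes L$ and $(A\otimes E_0)\rtimes L$ have zero $K$-theory, and so does their quotient. Hence the quotient of $(A\otimes E)\rtimes\Gamma$ by $(A\otimes I)\rtimes\Gamma$ has zero $K$-theory. It follows that $K_\bullet((A\otimes E)\rtimes\Gamma)=0$, which contradicts the maximality of $I$.
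\end{proof}

The tower in the next proof is an instance of Meyer's phantom tower \cite{Me}.

\begin{theorem}\label{vanishing}
Suppose that $\Gamma$ has an affine isometric action which is locally in $\F$. If $K_\bullet(A\rtimes L)=0$ for all $L\in\F$, then $K_\bullet(A\rtimes\Gamma)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{slice}(2), we may assume that the Hilbert space is separable, and that $\F$ consists of the subgroups that fix a point of the countable set $S=\bigsqcup_n\Gamma/L_n$. The representation of $C_0(S)$ by compact operators on $\ell^2(S)$ defines a class $\theta\in KK^\Gamma(C_0(S),\C)$. Put $A_0=A$, and choose inductively exact triangles in $KK^\Gamma$
\[
A_k\otimes C_0(S)\xrightarrow{\ 1\otimes\theta\ }A_k\xrightarrow{\ \iota_k\ }A_{k+1}\longrightarrow .
\]
Let $A_\infty$ be the homotopy colimit of the maps $\iota_k$.

Suppose that $K_\bullet(A_k\rtimes L)=0$ for all $L\in\F$. For any subgroup $G<\Gamma$, Green's imprimitivity theorem gives
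\[
K_\bullet\big((A_k\otimes C_0(S))\rtimes G\big)\cong\bigoplus_{[\sigma]\in G\backslash S}K_\bullet(A_k\rtimes G_\sigma)=0 .
\]
So $\iota_k$ induces an isomorphism on $K_\bullet(-\rtimes G)$. Taking $G\in\F$ shows that $A_{k+1}$ satisfies the same assumption as $A_k$. By induction, and taking $G=\Gamma$, we get $K_\bullet(A\rtimes\Gamma)\cong K_\bullet(A_\infty\rtimes\Gamma)$.

Now let $L\in\F$ fix $\sigma\in S$. The homomorphism $\C\to C_0(S)$ given by the indicator function of $\sigma$ is a right inverse of $\theta$ in $KK^L$. Hence every $\iota_k$ vanishes in $KK^L$, and $A_\infty\cong0$ in $KK^L$. The same is then true of $A_\infty\otimes C$ for every $L$-algebra $C$. Proposition \ref{weak} gives $K_\bullet(A_\infty\rtimes\Gamma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\F$ be the family of those $L<\Gamma$ such that $BC(L',A)$ holds for all $L'<L$. By hypothesis the action is locally in $\F$. Apply Theorem \ref{vanishing} to $A\otimes N$ and use \eqref{MN}. The last assertion follows because the conjecture with coefficients passes to subgroups.
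\end{proof}

Following \cite{NP}, a group $G$ satisfies the conjecture \emph{with finite wreath products} if $G\wr F$ satisfies the conjecture with coefficients for every finite group $F$. This property passes to subgroups, to extensions and to overgroups of finite index \cite[Section 4]{NP}. It holds for a-T-menable groups and, by \cite{NP} building on \cite{La}, for hyperbolic groups and for lattices in simple Lie groups of real rank one.

\begin{proof}[Proof of Corollary \ref{cor}]
In case (1), each point stabilizer is a local stabilizer of that point. Case (2) follows from Proposition \ref{integral}. For (3), use Proposition \ref{cosets}: a subgroup with a finite orbit on $\Gamma/\Lambda$ is conjugate to a subgroup $L$ with $[L:L\cap\Lambda]<\infty$. If $\Lambda$ satisfies the conjecture with finite wreath products, then so does $L\cap\Lambda$, and hence so does every such $L$.
\end{proof}

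If $\Lambda$ is co-Haagerup, its orbits on $\Gamma/\Lambda$ are finite, and the stabilizer of a finite nonempty subset of $\Gamma/\Lambda$ is commensurable with $\Lambda$. So the hypothesis of Corollary \ref{cor}(3) is then the hypothesis of \cite{D}.

The main theorem can be iterated within the class of \cite{NP}.

\begin{corollary}
Let $\Gamma$ act by affine isometries on $H$. If every point has a local stabilizer satisfying the conjecture with finite wreath products, then $\Gamma$ satisfies the conjecture with finite wreath products.
\end{corollary}

\begin{proof}
Let $F$ be a finite group of order $m$. The group $G=\Gamma\wr F$ acts on $H^F$. Fix $y=(y_f)\in H^F$, and let $L=G(y,\eps)$. The subgroup $L\cap\Gamma^F$ has index at most $m$ in $L$. By Schreier's lemma, it is generated by products of at most $2m-1$ elements that each move $y$ by less than $\eps$. It is therefore contained in $\prod_f\Gamma(y_f,2m\eps)$. For small $\eps$, this product satisfies the conjecture with finite wreath products, and hence so does $L$. Now apply Theorem \ref{main} to $G$.
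\end{proof}

\section{Application to the Novikov conjecture}\label{novikov}

In this section crossed products are reduced. Injectivity of the assembly map implies the Novikov conjecture \cite{BCH}. Since Theorem \ref{main} holds one coefficient algebra at a time, it can be combined with Higson's method \cite{Hi} for proving injectivity. We need three known facts.
\begin{itemize}
\item If a countable group $L$ coarsely embeds into a Hilbert space, then it acts affinely on a compact convex metrizable space $Z$ such that the groupoid $Z\rtimes L$ has a continuous proper function of negative type \cite[Section 6]{STY}.
\item If $\Omega$ is a compact metrizable $L$-space and $\Omega\rtimes L$ has such a function, then $BC(L,C(\Omega)\otimes A)$ holds for every $L$-algebra $A$ \cite{Tu,STY}.
\item If a compact metrizable $\Gamma$-space $\Omega$ is equivariantly contractible for each finite subgroup of $\Gamma$, then $K^{top}_\bullet(\Gamma,A)\to K^{top}_\bullet(\Gamma,C(\Omega)\otimes A)$ is bijective \cite{Hi,CEO}.
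\end{itemize}

\begin{theorem}\label{injective}
Let $\Gamma$ act by affine isometries on a Hilbert space. If every point has a local stabilizer that coarsely embeds into a Hilbert space, then the assembly map of $\Gamma$ is split injective for all coefficients. In particular, $\Gamma$ satisfies the Novikov conjecture.
\end{theorem}

\begin{proof}
Take coarsely embeddable groups $L_n$ as in Lemma \ref{slice}(2), and $L_n$-spaces $Z_n$ as in the first fact. Let
\[
\Omega_n=\{\phi:\Gamma\to Z_n\;:\;\phi(lg)=l\phi(g)\text{ for all }l\in L_n,\ g\in\Gamma\},
\]
with $\Gamma$ acting by right translation, and put $\Omega=\prod_n\Omega_n$. This is a compact convex metrizable space with an affine action of $\Gamma$. Each finite subgroup fixes a point of $\Omega$, so $\Omega$ is equivariantly contractible for it.

Evaluation at the identity gives an $L_n$-equivariant map $\Omega\to Z_n$. Pulling back the function of negative type, we obtain $BC(L,C(\Omega)\otimes A)$ for every $L<L_n$. By Theorem \ref{main}, $BC(\Gamma,C(\Omega)\otimes A)$ holds. The third fact and the naturality of assembly for $A\to C(\Omega)\otimes A$ now provide a left inverse of the assembly map with coefficients in $A$.
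\end{proof}

By Propositions \ref{cosets} and \ref{integral}, this covers groups with a coarsely embeddable co-amenable subgroup, and groups acting on CAT(0) cube complexes with coarsely embeddable vertex stabilizers.

\begin{corollary}
Every countable group of birational transformations of the complex projective plane satisfies the Novikov conjecture.
\end{corollary}

\begin{proof}
Lonjou and Urech \cite{LU} construct an action of the plane Cremona group on a CAT(0) cube complex whose vertex stabilizers are automorphism groups of smooth projective rational surfaces $Y$. The kernel of the action of $\operatorname{Aut}(Y)$ on $\operatorname{Pic}(Y)\cong\Z^r$ preserves a very ample class, so it embeds in some $PGL_n(\C)$. A countable subgroup of $\operatorname{Aut}(Y)$ is thus an extension of two linear groups. It is exact by \cite{GHW,KW}, and hence coarsely embeddable. Apply Theorem \ref{injective}.
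\end{proof}

\section{Free abelianized extensions and lattices in products}\label{examples}

We end with two families of examples. The first consists of free actions that are not metrically proper, and to which the main theorem applies. The second marks the limit of the theorem.

\subsection{The groups $F/[R,R]$}

\begin{proof}[Proof of Corollary \ref{magnus}]
Put $Q=F/R$ and $\Gamma=F/[R,R]$, and write $\bar w$ for the image in $Q$ of $w\in F$. Let $X$ be the set of oriented edges of the Cayley graph of $Q$ with respect to a basis of $F$, and let $\partial:\Z^{(X)}\to\Z^{(Q)}$ be the boundary map. Let $b(w)\in\Z^{(X)}$ be the chain traced by the path with label $w$ starting at $1$. This is the cocycle of the classical Magnus embedding, and $\partial b(w)=\bar w-1$.

The fundamental group of the graph is $R$, and for $w\in R$ the chain $b(w)$ is the homology class of $w$. So for $w\in R$, we have $b(w)=0$ if and only if $w\in[R,R]$. In particular $b$ descends to $\Gamma$.

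Suppose that $w$ fixes $v\in\Z^{(X)}$, that is, $\bar wv+b(w)=v$. Applying $\partial$, we see that $1+\partial v$ is a finitely supported integer function on $Q$, invariant under $\bar w$, with sum $1$. Then $\bar w$ has finite order, and this order divides $1$. So $w\in R$ and $b(w)=0$, whence $w$ is trivial in $\Gamma$. By Proposition \ref{integral}, every point of $\ell^2(X)$ has a trivial local stabilizer. Theorem \ref{main} gives the first assertion.

For the second, we adapt an argument used by Chifan and Ioana \cite{CI} for wreath products. Let $Q$ be infinite with property (T). Then $Q$ is not free, so the abelian group $M=R/[R,R]$ is nonzero. It embeds $Q$-equivariantly in $\Z^{(X)}$, so any nonzero $m\in M$ has an infinite $Q$-orbit.

Let $\psi$ be a function of conditionally negative type on $\Gamma$, and let $\xi_t$ be the cyclic unit vector associated with $e^{-t\psi}$. Let $\nu_t$ be its spectral measure on the dual group $\widehat M$. For $g\in\Gamma$, we have $\|\bar g\nu_t-\nu_t\|\le2\|g\xi_t-\xi_t\|$ in total variation, and this tends to $0$ as $t\to0$. Apply property (T) to the square roots of the densities of the $\nu_t$ with respect to quasi-invariant measures. This gives $\sup_{q\in Q}\|q\nu_t-\nu_t\|\to0$. Hence $e^{-t\psi}\to1$ uniformly on the orbit of $m$. So $\psi$ is bounded on an infinite set, and is not proper.
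\end{proof}

The action is free, so $\Gamma$ is torsion-free. It follows that $C^*_r(F/[R,R])$ has no nontrivial idempotent, whatever the group $F/R$ is.

\subsection{Lattices in products and point stabilizers}\label{lattices}

Choose a quadratic form in five variables over a totally real cubic field, with signatures $(3,2)$, $(4,1)$ and $(5,0)$ at the three real places. A suitable subgroup $\Gamma$ of finite index in its integral orthogonal group is a torsion-free cocompact lattice in
\[
G_1\times G_2=SO_0(3,2)\times SO_0(4,1).
\]
Its projection to $G_2$ is injective with dense image (see \cite{Mo}). The group $G_1$ has property (T). The group $G_2$ is a-T-menable \cite{CCJJV}, so it has a continuous metrically proper affine isometric action on a Hilbert space $H$. We let $\Gamma$ act on $H$ through $G_2$. Lattices of this kind were studied by Cornulier \cite{CoT} in connection with relative property (T).

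\begin{proposition}\label{sharp}
All point stabilizers of $\Gamma$ in $H$ are a-T-menable, so for all their subgroups the maximal assembly map is bijective for all coefficients. However, the maximal assembly map of $\Gamma$ with coefficients in $C_0(X)$, where $X=G_2/SO(4)$, is not surjective.
\end{proposition}

\begin{proof}
A point stabilizer is relatively compact in $G_2$, so it embeds in $SO(4)$. Being torsion-free, it embeds in $SO(4)/\{\pm1\}\cong SO(3)\times SO(3)$. Countable subgroups of $GL_2(\C)$ are a-T-menable \cite{GHW}, hence so are countable subgroups of $SO(3)=SU(2)/\{\pm1\}$. The first assertion now follows from \cite{HK}.

The reduced assembly map of $\Gamma$ is injective for all coefficients \cite{Ka}, and it factors through the maximal one. So it suffices to show that $K_0(C_0(X)\rtimes_{\max}\Gamma)\to K_0(C_0(X)\rtimes_r\Gamma)$ is not injective.

The quotient $M=\Gamma\backslash(G_1\times X)$ is a closed manifold, on which $G_1$ acts by right translation. The symmetric imprimitivity theorem identifies the above map with
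\[
K_0(C(M)\rtimes_{\max}G_1)\to K_0(C(M)\rtimes_rG_1).
\]
Let $e\in C(M)\rtimes_{\max}G_1$ be the image of the Kazhdan projection of $C^*_{\max}(G_1)$. It vanishes in the reduced crossed product, because $G_1$ is not compact. We show that $[e]\neq0$ by pairing it with a transversally elliptic operator.

The complex exterior bundle of $T^*X$ descends to $M$. Let $\mathcal L$ be its space of $L^2$-sections, graded by parity. It carries a covariant representation of $(C(M),G_1)$. Let $P=d+d^*$ be the de Rham operator in the $X$ direction. It is a symmetric first order operator on a closed manifold, so it is essentially self-adjoint. It is odd, commutes with $G_1$, and has bounded commutators with $C^\infty(M)$.

For $f\in C_c^\infty(G_1)$, the operator $f(P+i)^{-1}$ maps $\mathcal L$ boundedly into the first Sobolev space. Indeed, derivatives along $G_1$ can be transferred to $f$. Derivatives along $X$ commute with $f$, and are controlled by the Weitzenb\"ock inequality $\|\nabla^X\xi\|^2\le\|P\xi\|^2+C\|\xi\|^2$. By Rellich's lemma, $f(P+i)^{-1}$ is compact. So $(\mathcal L,P)$ defines a class in $K^0(C(M)\rtimes_{\max}G_1)$.

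The projection $e$ commutes with $P$, and its range consists of the $G_1$-invariant sections. These are the $\Gamma$-invariant locally square integrable forms on $X$. Since $\Gamma$ is dense in $G_2$, they are $G_2$-invariant, so they are spanned by $1$ and the volume form. Both have even degree. The pairing of $[e]$ with $(\mathcal L,P)$ is therefore $2$, and $[e]\ne0$.
\end{proof}

So in the maximal version of Theorem \ref{main}, local stabilizers cannot be replaced by point stabilizers. In this example every local stabilizer is equal to $\Gamma$, because a dense subgroup of a connected group is generated by its intersection with any neighbourhood of the identity.

\end{document}
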